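\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\orb}{\operatorname{orb}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}

\title[Open and dense triviality of centralizers]
{Trivial centralizers are $C^r$-open and dense among Axiom A diffeomorphisms with no cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

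\begin{document}

\begin{abstract}
We prove that on every closed connected manifold, and for every $2\le r\le\infty$, a $C^2$-open and $C^r$-dense set of Axiom A diffeomorphisms with no cycles commute with no $C^1$ diffeomorphism other than their own powers. Nothing is assumed about the dimension, transitivity, strong transversality or the existence of sinks and sources. In particular the result applies to Anosov and to Morse--Smale diffeomorphisms. It answers a question of Rocha and Varandas for all $r\ge2$. The corresponding statement for $r=1$ is known to be false.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

\subsection*{Introduction}

Smale's twelfth problem \cite{Sm} asks whether a typical $C^r$ diffeomorphism commutes only with its own powers. Here ``typical'' may refer to a dense, a residual, or an open and dense set. For $r=1$ the answer is known. The property is residual, as shown by Togawa \cite{To} in the Axiom A case and by Bonatti, Crovisier and Wilkinson \cite{BCW} in general. It does not hold on an open and dense set \cite{BCVW}, although it holds on some open sets of Anosov diffeomorphisms of $\mathbb T^2$, $\mathbb T^3$ and $\mathbb T^4$ \cite{BF}.

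For $r\ge2$, Kopell \cite{Ko} obtained an open and dense set on the circle. In higher dimension the problem has remained open even under hyperbolicity. Palis and Yoccoz \cite{PY1} treated $C^\infty$ Axiom A diffeomorphisms with strong transversality. They found a residual set, which can be taken open when there is a periodic sink or source. They also found an open and dense set of $C^\infty$ Anosov diffeomorphisms of tori \cite{PY2}. Fisher \cite{Fi08} replaced strong transversality by the no cycles condition, and there are analogues for $C^\infty$ flows \cite{BFH}. These arguments use smooth linearization, which forces the centralizer into a finite dimensional group. In finite regularity the local centralizer of a contraction may be infinite dimensional, and open and dense sets were obtained for surfaces \cite{Ro,Fi08} and on basins of codimension one attractors \cite{Fi09}.

Rocha and Varandas \cite{RV} removed the restrictions on regularity and dimension as far as the recurrent dynamics is concerned. They proved that a homeomorphism which commutes with an expansive map having the periodic gluing orbit property, and which preserves each of its periodic orbits, is a power of that map. Hence a $C^r$-generic diffeomorphism has trivial centralizer when restricted to a hyperbolic basic set. This requires infinitely many conditions on the periodic orbits, so it yields no open set, and it gives no information on the wandering set. The first question at the end of \cite{RV} is whether triviality is $C^r$-open and dense among Anosov diffeomorphisms, and among Axiom A diffeomorphisms with no cycles. We answer both parts affirmatively for every $r\ge 2$.

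\subsection*{Preliminaries}

Let $M$ be a closed connected Riemannian manifold of dimension $d$. We write $\cZ^1(f)$ for the group of $C^1$ diffeomorphisms commuting with $f$, and call it \emph{trivial} if it equals $\{f^n:n\in\ZZ\}$. In that case all smoother centralizers are trivial too. Let $\cH^r(M)$ be the open subset of $\Diff^r(M)$ formed by the Axiom A diffeomorphisms with no cycles.

A \emph{basic set} is a transitive, locally maximal hyperbolic set. An \emph{attractor} is a basic set with a trapping neighborhood; it may be a periodic sink or the whole of $M$. A \emph{repeller} is an attractor of $f^{-1}$. Basins are denoted by $B(\cdot)$. If $p$ is periodic, $F$ always denotes the power of $f$ given by the period of $p$. We say that $p$ has \emph{simple spectrum} if the eigenvalues of $DF(p)$ are simple and only complex conjugate ones have the same modulus.

We use the following standard facts \cite{HPS,KH,Sh}, and their versions for $f^{-1}$.

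\begin{enumerate}
\item[(H1)] A basic set of $f$ has a continuation for every $f'$ that is $C^1$-close to $f$. The conjugacy is uniformly H\"older, lies within $O(\dist_{C^0}(f,f'))$ of the inclusion, and respects the bracket $[y,z]=W^s_\loc(y)\cap W^u_\loc(z)$. Local invariant manifolds depend continuously on the point and on the diffeomorphism.
\item[(H2)] If $p$ is a periodic point of an attractor $A$, then $W^u(\orb p)$ is a dense subset of $A$ and $W^s(\orb p)$ is dense in $B(A)$. If $A\ne M$, then $A$ has empty interior and $f$ acts freely and properly discontinuously on $B(A)\setminus A$. If $f\in\cH^1(M)$, there are finitely many attractors, the union of their basins is dense, and nearby diffeomorphisms have no attractors other than their continuations.
\item[(H3)] Let $f$ be $C^2$. The stable manifolds foliate $B(A)$, with H\"older tangent field $E^s$. A \emph{stable box} is a small open set $O\subset B(A)$ with a map $q:O\to\RR^m$, depending continuously on $f$, whose fibers are the plaques. The map $q$ is H\"older, and it has a H\"older inverse on any small $C^1$ disc whose tangent spaces meet $E^s$ only at zero. The exponents are locally uniform in $f$.
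\item[(H4)] Suppose that the terms of a series of functions decay exponentially and that their H\"older constants, for a fixed exponent, grow at most exponentially. Then the sum is H\"older, with an exponent depending only on these data.
\end{enumerate}

We have no a priori bound on the derivative of an element of $\cZ^1(f)$. The next observation will serve as a substitute.

\begin{lemma}\label{le:cont}
Let $O$ be a small stable box, or a small relatively open subset of a basic set. Let $x_t,y_t$ be paths in $O$ such that $\dist(f^nx_t,f^ny_t)\to0$ as $n\to+\infty$, uniformly in $t$. If $x_t$ and $y_t$ lie on the same stable plaque for one value of $t$, then they do so for all $t$.
\end{lemma}

\begin{proof}
By expansivity, if $O$ is small there is $\varepsilon>0$ such that $\sup_{n\ge0}\dist(f^nx,f^ny)$ is smaller than $\varepsilon/2$ for points on the same plaque and larger than $\varepsilon$ for points on different plaques. Along our paths this supremum is continuous in $t$.
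\end{proof}

The uniform convergence in Lemma~\ref{le:cont} persists when a homeomorphism commuting with $f$ is applied to both paths.

Finally, \emph{generic} will mean residual in $\Diff^\infty(M)$ or in $\cH^\infty(M)$. Once continuations are chosen and radii are taken rational, each exceptional set below has the form $\{f:(f,\zeta)\in E\text{ for some }\zeta\}$, where $\zeta$ is a finite dimensional parameter and $E$ is a countable union of locally closed sets. By second countability it suffices to work in a small product $\mathcal V\times Q$, with $Q$ compact, in which such a set is closed. Its projection to $\mathcal V$ is then closed. So we only need to perturb a given $f\in\mathcal V$ in such a way that no $\zeta\in Q$ is exceptional.

\subsection*{Statement of the main results}

\begin{maintheorem}\label{thm:A}
There is a $C^2$-open set $\mathcal T\subset\cH^2(M)$ such that:
\begin{enumerate}
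\item $\cZ^1(f)$ is trivial for every $f\in\mathcal T$;
\item $\mathcal T\cap\Diff^r(M)$ is $C^r$-dense in $\cH^r(M)$ for every $2\le r\le\infty$.
\end{enumerate}
\end{maintheorem}

The range of $r$ is optimal, since on the circle the diffeomorphisms with trivial centralizer have empty $C^1$-interior \cite{BCVW}. To our knowledge, for finite $r\ge2$ and $d\ge3$ even density was unknown among Morse--Smale diffeomorphisms. For $r=\infty$ the new part is the openness in the absence of sinks and sources, together with the passage from $C^\infty$ to $C^1$ symmetries.

Anosov and Morse--Smale diffeomorphisms form open subsets of $\cH^r(M)$, and the latter exist on every manifold. So we obtain the following.

\begin{maincorollary}
Let $2\le r\le\infty$. The $C^1$-centralizer is trivial on an open and dense set of $C^r$ Anosov diffeomorphisms of $M$, transitive or not, and on an open and dense set of $C^r$ Morse--Smale diffeomorphisms. In particular, it is trivial on a nonempty open subset of $\Diff^r(M)$.
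\end{maincorollary}

The first half of the proof concerns a single attractor and needs no global hypothesis. For attractors, it replaces the residual set of \cite{RV} by an open and dense one.

\begin{maintheorem}\label{thm:B}
Let $\mathcal U\subset\Diff^1(M)$ be an open set on which the continuation $f\mapsto A_f$ of an attractor is defined. There is a $C^2$-open subset of $\mathcal U\cap\Diff^2(M)$, which is $C^r$-dense in $\mathcal U\cap\Diff^r(M)$ for all $2\le r\le\infty$, such that for $f$ in this set every $g\in\cZ^1(f)$ coincides on $A_f$ with a power of $f$.
\end{maintheorem}

To prove openness we fix a generic smooth $f$ and a sequence $f_\nu\to f$ in the $C^2$ topology, and we show that the conclusion holds for all large $\nu$. The symmetries of $f_\nu$ need not converge. However, on the strongest stable direction of a periodic point they act by scalars, and modulo powers of $f_\nu$ these scalars form a relatively compact set (Section~\ref{sec:contr}). We use this compactness to trap the orbits of the whole centralizer, first on attractors (Section~\ref{sec:attr}) and then on their basins (Section~\ref{sec:basin}). Objects attached to $f_\nu$ carry the subscript $\nu$, which is dropped when the context is clear.

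Several ingredients are borrowed. Playing the structure at an attractor against the structure at a repeller goes back to Kopell \cite{Ko}. The reduction to one periodic stable manifold and the use of its homoclinic points are due to Palis and Yoccoz \cite{PY1}. The function $\Delta$ of Section~\ref{sec:attr} is the periodic cycle functional of Katok and Kononenko \cite{KK} for the Jacobian. The dimension counts are of the kind used in \cite{SYC}.

\section{Centralizers along a periodic stable manifold}\label{sec:contr}

Let $f$ be $C^2$, let $p$ be a hyperbolic periodic point with simple spectrum, and put $W=W^s(p)$. Write $T_pW=E_1\oplus\dots\oplus E_k$, where each $E_j$ is identified with $\RR$ or $\CC$ so that $L=DF(p)$ acts on it as multiplication by $\lambda_j$, and $|\lambda_1|<\dots<|\lambda_k|<1$. We take the sum to be orthogonal and denote the projections by $\pr_j$, $\pr_{\le j}$ and $\pr_{>j}$. If $g\in\cZ^1(f)$ fixes $p$, then $Dg(p)$ commutes with $L$, so it acts on $E_j$ as multiplication by a scalar $c_j(g)$.

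We work in a small ball of a $C^2$ chart of $W$ centered at $p$. The chart depends continuously on $f$, and constants are uniform on a $C^2$-neighborhood of $f$. Fix $\theta\in(|\lambda_k|,1)$. The first lemma is a form of the discrete Levinson theorem (compare \cite{BL}).

\begin{lemma}\label{le:level}
For $y\neq y'$ in $W$ there is a unique $j$, called the \emph{level} of the pair, such that
\[
F^ny-F^ny'=L^ne+o(|\lambda_j|^n)\quad\text{for some }e\in E_j\setminus\{0\}.
\]
On pairs in the ball that are equal or have level at most $j$, the function
$e_j(y,y')=\lim\lambda_j^{-n}\pr_j(F^ny-F^ny')$ is bounded, and it is continuous in $(f,y,y')$.
\end{lemma}

\begin{proof}
We may assume that $y,y'$ are in the ball. The vectors $v_n=F^ny-F^ny'$ satisfy $v_{n+1}=(L+B_n)v_n$ with $\|B_n\|\le\varepsilon\theta^n$, where $\varepsilon$ is small if the ball is small. So the cones $C_i=\{|\pr_{>i}v|>|\pr_{\le i}v|\}$, $0\le i\le k$, are forward invariant. Note that $C_0$ contains all nonzero vectors and that $C_k$ is empty.

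Let $j$ be the least index such that $v_n$ never enters $C_j$. Then
\[
|\pr_{\le j}v_{n+1}|\le(|\lambda_j|+2\varepsilon\theta^n)\,|\pr_{\le j}v_n|,
\]
which gives $|v_n|\le C|\lambda_j|^n|v_0|$ with a uniform $C$. Since $v_n$ eventually lies in $C_{j-1}$, the analogous lower estimate for $\pr_{>j-1}v_n$ shows that $|\lambda_j|^{-n}|v_n|$ is bounded away from zero.

The bounded sequence $u_n=|\lambda_j|^{-n}v_n$ satisfies $u_{n+1}=|\lambda_j|^{-1}Lu_n+O(\theta^n)$. Hence its components in $E_i$, $i\ne j$, tend to zero, and $\lambda_j^{-n}\pr_jv_n$ converges to a nonzero limit. For all pairs of level at most $j$ the increments of this last sequence are $O(\theta^n)$ uniformly, which proves the second assertion.
\end{proof}

If $g\in\cZ^1(f)$ fixes $p$, then
\[
g(F^ny)-g(F^ny')=(Dg(p)+o(1))(F^ny-F^ny').
\]
So $g$ preserves levels, and on pairs of level at most $j$ we have
\begin{equation}\label{eq:ej}
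e_j(gy,gy')=c_j(g)\,e_j(y,y'),\qquad e_j(y,y'')=e_j(y,y')+e_j(y',y'').
\end{equation}
The \emph{slow coordinate} $\xi=e_k(\cdot,p):W\to E_k$ satisfies $\xi\circ g=c_k(g)\xi$. It is a $C^1$ submersion. Indeed, $\lambda_k^{-n}\pr_kDF^n$ also has increments $O(\theta^n)$, while $D\xi(p)=\pr_k$ and $\xi\circ F=\lambda_k\xi$.

The next lemma describes the affine structure of the strongest stable leaves (compare \cite{GK}).

\begin{lemma}\label{le:T}
For $v\in E_1$ and $y\in W$ there is a unique point $T_vy\in W$ with
\[
F^nT_vy-F^ny=L^nv+o(|\lambda_1|^n).
\]
The maps $T_v$ form an action of $E_1$ by $C^1$ diffeomorphisms, and $gT_v=T_{c_1(g)v}\,g$ for every $g\in\cZ^1(f)$ fixing $p$. Both $T_vy$ and $DT_v(y)$ are continuous in $(f,v,y)$ and locally H\"older in $(v,y)$, with a locally uniform exponent.
\end{lemma}

\begin{proof}
Uniqueness and the algebraic identities follow from Lemma~\ref{le:level} and \eqref{eq:ej}. The identity $FT_v=T_{\lambda_1v}F$ reduces existence to the case of small $y$ and $v$.

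Put $T^n_vy=F^{-n}(F^ny+L^nv)$. We have $\|DF^{-1}(x)\|\le|\lambda_1|^{-1}+C|x|$ and $\sum_j|F^jy|<\infty$. Backward induction on $j$ therefore gives
\[
|F^jT^n_vy-F^jy|\le C|\lambda_1|^j|v|\qquad(0\le j\le n),
\]
and shows that along these orbits $m$ backward iterations expand by at most $C|\lambda_1|^{-m}$. The point $F^{-1}(F^{n+1}y+L^{n+1}v)$ differs from $F^ny+L^nv$ by $O(\theta^n|\lambda_1|^n)$. Hence $|F^jT_v^{n+1}y-F^jT^n_vy|\le C\theta^n|\lambda_1|^j$ for $j\le n$, and $T^n_vy$ converges to a point with the required asymptotics.

With $z=T^n_vy$, the derivative $DT^n_v(y)=DF^n(z)^{-1}DF^n(y)$ equals
\[
I+\sum_{j<n}DF^{j+1}(z)^{-1}\big(DF(F^jy)-DF(F^jz)\big)DF^j(y).
\]
The $j$-th term is $O(|\lambda_1|^{-j}|\lambda_1|^j\theta^j)=O(\theta^j)$. So the derivatives converge uniformly. The H\"older estimates follow from (H4).
\end{proof}

The following lemma turns a family of invariants that separates points into a robust statement.

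\begin{lemma}\label{le:trap}
Let $f_\nu\to f$ in the $C^2$ topology and let $Y$ be a closed ball centered at $p$ in the chart. Let $\Phi_\nu,\Phi$ be maps from $Y$ to a metric space such that $\Phi$ is injective and $\Phi_\nu(y_\nu)\to\Phi(y)$ whenever $y_\nu\to y$. Let $G_\nu$ be a subgroup of $\cZ^1(f_\nu)$ fixing $p_\nu$. Assume that $\Phi_\nu(gy)=\Phi_\nu(y)$ whenever $g\in G_\nu$ and $y$ is joined to $p_\nu$ by a path $\gamma$ with $\gamma\cup g(\gamma)\subset Y$. Then, for large $\nu$, every $g\in G_\nu$ is the identity on $W^s(p_\nu)$.
\end{lemma}

\begin{proof}
We may shrink $Y$ so that Lemma~\ref{le:level} applies in it. By compactness there are $\varepsilon_\nu\to0$ such that $\Phi_\nu(y)=\Phi_\nu(y')$ implies $|y-y'|\le\varepsilon_\nu$. Let $Y'$ be the ball of half the radius, and follow a radius of $Y'$ from its center. As long as the image under $g\in G_\nu$ stays in $Y$, each point is moved by at most $\varepsilon_\nu$. So for large $\nu$ the image never reaches $\partial Y$, and
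\[
|gy-y|\le\varepsilon_\nu\qquad\text{for all }y\in Y',\ g\in G_\nu .
\]

The points having level at most $j$ with respect to $p$ form, together with $p$, the strong stable manifold tangent to $E_1\oplus\dots\oplus E_j$. It depends continuously on $f$ \cite{HPS}. Choose points $y_\nu\in Y'$ in these manifolds that converge to a point $y$ with $e_j(y,p)\ne0$. Since $e_j(gy_\nu,p_\nu)=c_j(g)e_j(y_\nu,p_\nu)$, we get $c_j(g)\to1$ uniformly in $g\in G_\nu$. But $c_j(G_\nu)$ is a subgroup of $\CC^*$, so it is trivial for large $\nu$.

Suppose now that $gy\ne y$ for some $y\in Y'$, and let $j$ be the level of this pair. By \eqref{eq:ej}, $e_j(g^my,y)=m\,e_j(gy,y)$ is unbounded. This contradicts Lemma~\ref{le:level}, because $g^my\in Y$ for all $m$. Thus $g$ is the identity on $Y'$, and hence on $W^s(p_\nu)$.
\end{proof}

\section{Trivial centralizers on attractors}\label{sec:attr}

Let $f$ be $C^2$, let $p$ be periodic, and put $\varphi=\log|\det Df|$. Given $y\in W^u(p)$, $z\in W^s(p)$, $w\in W^s(y)\cap W^u(z)$ and a H\"older function $\chi$, set
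\[
\Delta_\chi(y,w,z)=\sum_{n\in\ZZ}\big(\chi(f^nw)-\chi(f^ny)-\chi(f^nz)+\chi(f^np)\big),
\qquad\Delta=\Delta_\varphi .
\]
For a homoclinic point $z\in W^s(p)\cap W^u(p)\setminus\{p\}$, set
\[
S(z)=\sum_{n\in\ZZ}\big(\varphi(f^nz)-\varphi(f^np)\big).
\]
These series converge exponentially. If $g\in\cZ^1(f)$, then $\varphi\circ g-\varphi=\psi\circ f-\psi$ for the continuous function $\psi=\log|\det Dg|$. When $g(p)=p$, the contribution of $\psi$ telescopes to zero, so
\begin{equation}\label{eq:inv}
\Delta(gy,gw,gz)=\Delta(y,w,z),\qquad S(gz)=S(z).
\end{equation}

If $p$ lies in a basic set $\Lambda$, $y\in\Lambda\cap W^u_\loc(p)$ and $z\in\Lambda\cap W^s_\loc(p)$, we abbreviate $\Delta_\chi(y,[y,z],z)$ to $\Delta_\chi(y,z)$. The function $\Delta(y,z)$ is continuous in $(f,y,z)$ for the $C^2$ topology and H\"older in $(y,z)$. It vanishes if $y=p$ or $z=p$.

\subsection{Generic properties of $\Delta$}
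We start with a well known avoidance property.

\begin{lemma}\label{le:avoid}
Let $\gamma$ be an arc contained in a basic set and in an unstable manifold, and let $p$ be periodic. Then $p\notin\omega(x)$ for some $x\in\gamma$.
\end{lemma}

\begin{proof}
Use an adapted metric, in which $f$ expands distances along local unstable manifolds by $\kappa>1$. Choose $m$ with $\kappa^m\ge4(m+1)$. Choose $\rho$ so small that arcs of diameter $\rho$ remain in local unstable manifolds for $m$ iterates. After iterating and passing to a subarc, $\gamma$ has diameter $\rho$.

For each $0\le j<m$, the points of $\gamma$ that $f^j$ sends to the ball $B(p,\eta)$ form a set of diameter $O(\eta)$. The distance to an endpoint of $\gamma$ takes all values in $[0,\rho/2]$, and its values on these sets are covered by $m$ intervals of length $O(\eta)$. So, for a small fixed $\eta$, there is a subarc of diameter at least $\rho/(4(m+1))$ whose iterates of order $0,\dots,m-1$ miss $B(p,\eta)$. Its image under $f^m$ contains an arc of diameter $\rho$. Repeat the construction and intersect the resulting nested subarcs of $\gamma$.
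\end{proof}

In the next lemma the orbits involved may return to the support of the perturbation. The point is that they visit only a bounded number of its components before their effect becomes negligible.

\begin{lemma}\label{le:pert}
Let $f$ be $C^\infty$ and let $p$ be a periodic point of a basic set $\Lambda$. Let $z\in\Lambda\cap W^s(p)\setminus\{p\}$ be homoclinic or satisfy $p\notin\alpha(z)$. Let $Q_1$ be a compact subset of $\Lambda\cap W^u_\loc(p)\setminus\{p\}$. Let $Q_2$ be either $\{p\}$ or another such set, disjoint from $Q_1$.

Given $i_0$, there are arbitrarily $C^\infty$-small perturbations $f'$ of $f$, equal to $f$ near the closure of the orbit of $z$, with the following property. For every $(y,y')\in Q_1\times Q_2$ there is $i\ge i_0$ such that, for $f'$,
\[
\Delta(Hy,F^iz)\ne\Delta(Hy',F^iz),
\]
where $H$ is the conjugacy given by \textup{(H1)}.
\end{lemma}

\begin{proof}
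We fix $r\ge2$ and construct a smooth perturbation that is $C^r$-small. Put $z_i=F^iz$ and $Q=(Q_1\cup Q_2)\setminus\{p\}$. Let $N$ be a large integer, to be chosen at the end.

\smallskip\noindent\emph{Step 1: the support.}
For a set $I$ of $N$ integers larger than $i_0$, put $X_i=[Q,z_i]$ and $X=\bigcup_{i\in I}X_i$. The $X_i$ are disjoint compact sets, and they miss $W^s_\loc(p)\cup W^u_\loc(p)$. We claim that if the elements of $I$ are large and far apart, then
\begin{equation}\label{eq:star}
X\text{ is disjoint from the closure of }\ \bigcup_{n\ge1}f^{-n}(X)\ \cup\ \orb(z).
\end{equation}

Fix $i_1$ with $z_{i_1}\in W^s_\loc(p)$. For $1\le m\le i-i_1$ we have $F^{-m}[y,z_i]=[F^{-m}y,z_{i-m}]$. This point is not in $X$ if the gaps of $I$ are large, because $F^{-m}Q\cap Q=\emptyset$ for large $m$. The intermediate iterates of $f$ lie near the other points of $\orb(p)$.

The remaining backward iterates of $X$, and those of $z_{i_1}$, lie in $\Gamma=\bigcup_{n\ge0}f^{-n}W^u_\varepsilon(z_{i_1})$. As $\min I\to\infty$, we may let $\varepsilon\to0$, and $X$ converges to $Q$. If $p\notin\alpha(z)$, the closure of the backward orbit of $z_{i_1}$ misses $W^u(p)\supset Q$, so $\overline\Gamma$ misses $X$. If $z$ is homoclinic, $\overline\Gamma$ lies in a fixed compact part of $W^u(\orb p)$. Near $Q$ this part is contained in $W^u_\loc(p)$, so again $\overline\Gamma$ misses $X$. This proves \eqref{eq:star}.

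Put $\kappa=1/(2\log\operatorname{Lip}f^{-1})$. It follows from \eqref{eq:star} that, for small $t$,
\begin{equation}\label{eq:gap}
\begin{gathered}
\text{two visits of an orbit to the $t$-neighborhood of $X$}\\
\text{are more than $\kappa\log(1/t)$ iterates apart.}
\end{gathered}
\end{equation}
From now on the constants in $O(\cdot)$ may depend on $r$ and $I$. The numbers $\kappa$, $\kappa'$, $C_0$, $N_0$ and $\alpha$ do not.

\smallskip\noindent\emph{Step 2: the perturbations.}
For $j\in I$, choose smooth coordinates in which $W^u_\loc(z_j)\subset\{x_d=0\}$. For small $\delta>0$ let $Y_j=\zeta_j(x)\,x_d\,\partial/\partial x_d$. Here $\zeta_j$ equals $1$ near $[Q_1,z_j]$, is supported in the $2\delta$-neighborhood of that set, and has $k$-th derivatives $O(\delta^{-k})$. Then $\|Y_j\|_{C^k}=O(\delta^{1-k})$. The function $\beta_j=\operatorname{div}Y_j$ equals $1$ on $[Q_1,z_j]$ and has Lipschitz constant $O(1/\delta)$.

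Put $\eta=\delta^r$. For $a\in[-\eta,\eta]^I$, let $f_a=f\circ h_a$, where $h_a$ is the time one map of $\sum a_jY_j$. Then $f_a\to f$ in the $C^r$ topology as $\delta\to0$. By (H1), the conjugacy $H_a$ is within $O(\delta\eta)$ of the inclusion. So the functions $\varphi_a=\log|\det Df_a|\circ H_a$ are uniformly H\"older on $\Lambda$, and
\[
\varphi_a=\varphi+\sum_ja_j\beta_j+O(\delta\eta)
\]
in the supremum norm. If $\chi$ has bounded H\"older norm and $|\chi|\le\varepsilon$, then $\Delta_\chi=O(\varepsilon\log(1/\varepsilon))$, as one sees by splitting the series at $|n|\asymp\log(1/\varepsilon)$. Hence the quantity of interest for $f_a$ is
\begin{equation}\label{eq:lin}
\Delta_{\varphi_a}(y,z_i)=\Delta(y,z_i)+\sum_ja_j\Delta_{\beta_j}(y,z_i)+O\big(\delta\eta\log(1/\delta)\big).
\end{equation}

\smallskip\noindent\emph{Step 3: returns.}
Let $y\in Q$, $i\in I$ and $w=[y,z_i]$. By \eqref{eq:star}, for small $\delta$,
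\[
\Delta_{\beta_j}(y,z_i)=\sum_{n\ge0}\big(\beta_j(f^nw)-\beta_j(f^ny)\big).
\]
The distance between $f^nw$ and $f^ny$ decays exponentially. So for a suitable $C_0$ the terms with $n>C_0\log(1/\delta)$ add up to $O(\delta)$.

Suppose that $\beta_j(f^nw)\ne0$ for some $n\ge1$. Then $n>\kappa\log(1/2\delta)$ by \eqref{eq:gap}. Thus $f^ny$ is within $\delta^{\kappa'}$ of $X_j$, for a fixed small $\kappa'\in(0,1)$. Say that $y$ \emph{visits} $j$ if $f^ny$ is within $\delta^{\kappa'}$ of $X_j$ for some $0\le n\le C_0\log(1/\delta)$. By \eqref{eq:gap}, $y$ visits at most $N_0=1+C_0/(\kappa\kappa')$ indices. If it does not visit $j$, then
\[
\Delta_{\beta_j}(y,z_i)=\beta_j([y,z_i])+O(\delta).
\]
The first term on the right is $1$ if $i=j$ and $y\in Q_1$, and it is $0$ otherwise.

\smallskip\noindent\emph{Step 4: choice of $a$.}
For $(y,y')\in Q_1\times Q_2$, put $G_i(a)=\Delta_{\varphi_a}(y,z_i)-\Delta_{\varphi_a}(y',z_i)$. Let $J\subset I$ consist of the indices visited by neither point. Then $\#J\ge N-2N_0$. By \eqref{eq:lin}, for $i\in J$ we have
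\[
G_i(a)=G_i(0)+a_i+\sum_{j\notin J}b_{ij}a_j+O(\delta^{1/2}\eta),
\]
where the $b_{ij}$ do not depend on $a$. By Fubini's theorem, the proportion of parameters $a$ with $\max_i|G_i(a)|\le\delta^{1/2}\eta$ is $O(\delta^{(N-2N_0)/2})$.

By (H4), the $G_i(a)$ are $\alpha$-H\"older in $(y,y')$, uniformly in $\delta$ and $a$. So there is a net of $O(\delta^{-2d(r+1)/\alpha})$ pairs in $Q_1\times Q_2$ with this property: if all $G_i(a)$ vanish at some pair, then $\max_i|G_i(a)|\le\delta^{1/2}\eta$ at some pair of the net. Choose $N>2N_0+4d(r+1)/\alpha$. For small $\delta$ there is a parameter $a$ for which this happens at no pair of the net. Take $f'=f_a$.
\end{proof}

Let $p$ be a periodic point with simple spectrum in an attractor $A$ which is not a sink. Applying Lemma~\ref{le:T} to $f^{-1}$, we parametrize the strongest unstable manifold of $p$ by $\sigma(t)=T_tp$. It is contained in $A$. Every $g\in\cZ^1(f)$ fixing $p$ satisfies $g\sigma(t)=\sigma(\mu(g)t)$ for a scalar $\mu(g)$.

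\begin{proposition}\label{pr:gen1}
A generic $f\in\Diff^\infty(M)$ satisfies \textup{(P0)} below, and satisfies \textup{(P1)--(P3)} at every periodic point $p$ of every attractor $A$ which is not a sink.
\begin{enumerate}
\item[(P0)] All periodic points are hyperbolic with simple spectrum. Distinct periodic orbits of the same period have distinct Jacobians.
\item[(P1)] Homoclinic points of $p$ on distinct orbits have distinct values of $S$.
\item[(P2)] If $z$ is homoclinic and $y\ne y'$ lie in $W^u_\loc(p)$, then $\Delta(y,F^iz)\ne\Delta(y',F^iz)$ for infinitely many $i>0$.
\item[(P3)] If $z\in A\cap W^s_\loc(p)\setminus\{p\}$, then $t\mapsto\Delta(\sigma(t),z)$ does not vanish identically on any neighborhood of $0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Property (P0) follows from the Kupka--Smale theorem and small changes of the derivative at periodic points. For (P1), fix two homoclinic orbits and change the Jacobian at one point of one of them, without moving either orbit.

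For (P2), cover the pairs of distinct points, up to order, by countably many products $Q_1\times Q_2$ as in Lemma~\ref{le:pert}, and apply that lemma.

For (P3), Lemma~\ref{le:avoid} gives $t_0$ with $p\notin\omega(\sigma(t_0))$. Apply Lemma~\ref{le:pert} to $f^{-1}$, to the point $\sigma(t_0)$ and to $Q_2=\{p\}$. Passing to $f^{-1}$ exchanges the arguments of $\Delta$ and changes its sign. The perturbation does not affect the orbit of $\sigma(t_0)$, so the points $F^{-i}\sigma(t_0)$ remain on $\sigma$, with the same parameters, which tend to $0$.
\end{proof}

Let $\cR_1$ be the residual set of those $f$ such that both $f$ and $f^{-1}$ have these properties.

\subsection{Proof of Theorem~\ref{thm:B}}
The set $\cR_1$ is dense in every $\Diff^r(M)$, so the theorem follows from the next proposition.

\begin{proposition}\label{pr:attr}
Let $A$ be an attractor of $f\in\cR_1$, and let $f_\nu\to f$ in the $C^2$ topology. For large $\nu$, every $g\in\cZ^1(f_\nu)$ coincides on $A_\nu$ with a power of $f_\nu$.
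\end{proposition}

\begin{proof}
Fix a periodic point $p\in A$. An element of $\cZ^1(f_\nu)$ preserves periods and Jacobians of periodic orbits. By (P0), for large $\nu$ it preserves the orbit of $p_\nu$, and hence $A_\nu$ by (H2). After composing with a power of $f_\nu$ we may assume that it fixes $p_\nu$. If $A$ is a sink we are done, so assume that it is not. After composing with a power of $F$, we may also assume that $g$ belongs to the set
\[
\mathcal G_\nu=\{g\in\cZ^1(f_\nu):\ gp_\nu=p_\nu,\ \ |\mu(F)|^{-1}\le|\mu(g)|\le|\mu(F)|\},
\]
which is invariant under inversion.

Let $D\subset W^u_\loc(p)$ be a small closed ball centered at $p$. Let $K$ be the intersection of $A$ with a small closed ball of $W^s_\loc(p)$ centered at $p$. We have $F^{-1}D\subset D$ and $FK\subset K$, and we use the same letters for $f_\nu$. We claim that, for $g$ fixing $p$,
\begin{equation}\label{eq:br}
\Delta(gy,gz)=\Delta(y,z)
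\end{equation}
whenever $z,gz\in K$ and $y$ is joined to $p$ by a path $y_t$ such that $y_t,gy_t\in D$. Indeed, take a small neighborhood $O$ of $p$ in $A$; we may assume that it contains the compact set $[D,K]$. The path $g[y_t,z]$ starts at $gz=[p,gz]$. While it stays in $O$, Lemma~\ref{le:cont} for both time directions shows that it equals $[gy_t,gz]\in[D,K]$. So it never leaves $O$, and \eqref{eq:br} follows from \eqref{eq:inv}.

\smallskip\noindent\emph{Step 1: there is $j_0$ such that $g(F^{j_0}K)\subset K$ for all large $\nu$ and all $g\in\mathcal G_\nu$.}
Otherwise, along a subsequence, there are $g_\nu\in\mathcal G_\nu$ and points $z_\nu\in K$ with $z_\nu\to p$ and $g_\nu z_\nu\notin K$. Applying a positive power of $F$, we arrange that $g_\nu z_\nu\in K\setminus FK$, while still $z_\nu\to p$. We may assume that $g_\nu z_\nu\to z\ne p$ and $\mu(g_\nu)\to\mu\ne0$. For all $t$ in a fixed neighborhood of $0$, \eqref{eq:br} gives
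\[
\Delta(\sigma(\mu(g_\nu)t),g_\nu z_\nu)=\Delta(\sigma(t),z_\nu)\longrightarrow0 .
\]
Hence $\Delta(\sigma(\mu t),z)=0$ for all small $t$, contradicting (P3).

\smallskip
Now fix a homoclinic point $z$ of $p$, and let $z_\nu$ be its continuation.

\smallskip\noindent\emph{Step 2: there is $j_1$ such that $g(F^{-j_1}D)\subset D$ for all large $\nu$ and all $g\in\mathcal G_\nu$.}
Otherwise, along a subsequence, there are $g_\nu\in\mathcal G_\nu$ and paths from $p_\nu$ to points $y_\nu$, with diameters tending to zero, whose images lie in $D$ and end at $g_\nu y_\nu\in\partial D$. By Step 1, $g_\nu^{-1}F^iz_\nu\in K$ for all $i$ beyond a fixed bound. For such $i$, \eqref{eq:br} gives
\[
\Delta(g_\nu y_\nu,F^iz_\nu)=\Delta(y_\nu,g_\nu^{-1}F^iz_\nu)\longrightarrow0 .
\]
A limit point $y\in\partial D$ of $g_\nu y_\nu$ therefore satisfies $\Delta(y,F^iz)=0$ for all large $i$. This contradicts (P2) with $y'=p$.

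\smallskip\noindent\emph{Step 3: for large $\nu$, every $g\in\mathcal G_\nu$ maps $z_\nu$ into its own $F$-orbit.}
By Steps 1 and 2, the homoclinic point $gz_\nu$ lies in $F^jD\cap F^{-j}K$ for a fixed $j$. The stable and unstable manifolds of $p$ are transverse, so $gz_\nu$ is the continuation of one of finitely many homoclinic points of $f$. Since $S(gz_\nu)=S(z_\nu)$ and $S$ depends continuously on the diffeomorphism, the claim follows from (P1).

\smallskip\noindent\emph{Step 4.}
It remains to consider the group $G_\nu$ of those elements of $\cZ^1(f_\nu)$ which fix both $p_\nu$ and $z_\nu$. Choose $i_1$ so large that $F^iz_\nu\in K$ for $i\ge i_1$, and define
\[
\Phi_\nu(y)=\big(\Delta(y,F^iz_\nu)\big)_{i\ge i_1},\qquad y\in D,
\]
with values in a countable product of lines. The limit map $\Phi$ is injective by (P2). By \eqref{eq:br}, Lemma~\ref{le:trap} applies to $f_\nu^{-1}$. So for large $\nu$ the group $G_\nu$ acts trivially on $W^u(p_\nu)$, and hence on $A_\nu$ by (H2).
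\end{proof}

\section{Trivial centralizers on basins of attraction}\label{sec:basin}

Let $f\in\cH^2(M)$, let $A\ne M$ be an attractor, and let $p\in A$ be a periodic point with simple spectrum. Put $s=\dim W^s(p)$. With the notation of Section~\ref{sec:contr}, write
\[
\KK=E_1,\qquad\lambda=\lambda_1,\qquad c(g)=c_1(g),\qquad\tau(v)=T_vp .
\]
Thus $g\tau(v)=\tau(c(g)v)$ for $g\in\cZ^1(f)$ fixing $p$. Two points $\tau(v)$ and $\tau(v')$ lie on the same orbit if and only if $v'\in\lambda^\ZZ v$.

\subsection{Invariants along the strongest stable manifold}
Suppose that $x=\tau(v)$ lies in the basin of a repeller $R$ with unstable dimension $u$. We distinguish three cases, and in each we say when $v$ is \emph{regular}.

\smallskip\noindent\emph{Type I: $u=d$.}
Then $R$ is the orbit of a source $p'$, which we assume to have simple spectrum. Let $\xi$ be the slow coordinate of $f^{-1}$ on $W^u(p')$. Extend it to $B(R)$ by $\xi(f^jy)=\xi(y)$ for $j$ between $0$ and the period of $p'$ minus one. Put $\Theta(v)=\xi(x)$, and call $v$ regular if $\Theta(v)\ne0$.

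\smallskip\noindent\emph{Type II: $u<d<s+u$.}
If $E^s(x)$ and $E^u(x)$ are transverse, then
\[
V(v)=DT_v(p)^{-1}\big(E^s(x)\cap E^u(x)\big)
\]
is a nonzero proper subspace of $T_pW^s(p)$. Fix two different Pl\"ucker coordinates for subspaces of this dimension, relative to a complex eigenbasis of $L$. Call $v$ regular if transversality holds and both coordinates of $V(v)$ are nonzero. Let $\Theta(v)$ be their quotient.

\smallskip\noindent\emph{Type III: $s+u\le d$.}
Then $A$ is not a sink. Call $v$ regular if $E^s(x)\cap E^u(x)=\{0\}$. Let $\Pi$ be the projection of a stable box around $p$ onto $W^u_\loc(p)$ along the plaques. For small regular $v$, let $P(x)$ be a closed disc of $W^u(x)$ centered at $x$, contained in the box, and so small that $\Pi$ is injective on it. For $w\in P(x)$, put $\Delta(w)=\Delta(\Pi w,w,x)$.

\smallskip
Regularity is an open condition on $(f,v)$ and is invariant under $v\mapsto\lambda v$. In types I and II, $\Theta$ is continuous in $(f,v)$ and locally H\"older in $v$. If $g\in\cZ^1(f)$ fixes $p$ and preserves $R$, then in these two types
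\begin{equation}\label{eq:Theta}
\Theta(c(g)v)/\Theta(v)\ \text{ is locally constant in }v .
\end{equation}
In type I this holds because $g$ multiplies $\xi$ by a constant on each component of $B(R)$. In type II, differentiating $gT_v=T_{c(g)v}\,g$ at $p$ gives $V(c(g)v)=Dg(p)V(v)$, and $Dg(p)$ is diagonal in the eigenbasis.

For a small box $O\subset B(R)$, we let $q$ be the map given by (H3) for the unstable foliation if $u<d$, and we put $q=\xi$ if $u=d$.

\begin{proposition}\label{pr:gen2}
A generic $f\in\cH^\infty(M)$ has the following properties, for all $A$, $p$ and $R$ as above.
\begin{enumerate}
\item[(P4)] The regular parameters are dense in $\KK$.
\item[(P5)] In types I and II, let $c\in\KK^*\setminus\lambda^\ZZ$. Then $\Theta(cv)/\Theta(v)$ is not constant on any ball on which $v$ and $cv$ are regular with repeller $R$.
\item[(P6)] In type III, the following holds for a dense set of small regular $v$, where $x=\tau(v)$.
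\begin{enumerate}
\item The function $\Delta(w)$ does not vanish identically near $x$ in $P(x)$.
\item Suppose that $c\notin\lambda^\ZZ$ and that $cv$ is small and regular with the same repeller. Then there are points $w\in P(x)$ arbitrarily close to $x$ for which no $w'\in P(\tau(cv))$ satisfies both $\Pi w'=\Pi w$ and $\Delta(w')=\Delta(w)$.
\end{enumerate}
\item[(P7)] If $O\subset B(A)\cap B(R)$ is a small box and $y\ne y'$ lie in $W^s(p)\cap O$, then $q(T_vy)\ne q(T_vy')$ for some arbitrarily small $v$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $O\subset B(A)\cap B(R)$ be an open set disjoint from its iterates, and let $h$ be a diffeomorphism supported in $O$. For $f\circ h$, a point of $O$ keeps its backward orbit, and $h^{-1}x$ acquires the forward orbit of $x$. So inside $O$ the objects $E^u$, $q$ and $\xi$ do not change, whereas $W^s(p)$, the action $T$ and the map $\tau$ are transported by $h^{-1}$. Nothing changes off the orbit of $O$. We will also use that an $\alpha$-H\"older image of a subset of $\RR^m$ has Hausdorff dimension at most $m/\alpha$.

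\smallskip\noindent\emph{Proof of \textup{(P4)}.}
Fix a ball $I\subset\KK^*$. We look for a point $x\in\tau(I)$ and a small ball $O$ around it with two properties. First, $f^nx\notin\overline O$ for $n\ge1$. Second, there are points $x'$ arbitrarily close to $x$ which lie in the basin of a repeller and satisfy $f^{-n}x'\notin\overline O$ for $n\ge1$. If $\tau(I)\not\subset A$, any $x\in\tau(I)\setminus A$ will do, by (H2).

Suppose that $\tau(I)\subset A$. Lemma~\ref{le:avoid} for $f^{-1}$ gives $x\in\tau(I)$ with $p\notin\alpha(x)$. Since $x\in W^s(p)$, it follows that $x\notin\alpha(x)$. So for some small $\rho>0$ we have $\dist(f^nx,x)>3\rho$ for all $n\ne0$. No disc $W^s_\rho(y)$ with $y\in A$ is contained in $A$, for otherwise $A$, being a union of unstable manifolds, would have interior points. By compactness there is an open set $U\supset A$ with $f(U)\subset U$ whose closure contains none of these discs.

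Let $O$ be a ball around $x$ of radius less than $\rho$, with $\overline O\subset U$. Choose $x_m\in W^s_\rho(f^{-m}x)\setminus\overline U$. Then $f^mx_m\to x$. The backward iterates of $f^mx_m$ miss $\overline O$, because the first $m$ of them follow those of $x$ and the later ones lie outside $U$. The same is true for all points near $f^mx_m$, and some of these lie in the basin of a repeller.

In both cases, take $h$ close to the identity, supported in $O$, with $h(x')=x$ (a similar perturbation appears in \cite{Fi08}). For $f\circ h$, the point $x'$ belongs to $\tau(I)$ and to the basin of a repeller. A further small perturbation at this wandering point makes its parameter regular.

\smallskip\noindent\emph{Proof of \textup{(P5)}.}
We must exclude the identity $\Theta(v)=b\,\Theta(cv)$ on a ball $I$, for all $(b,c)$ in a small compact set. As $c\notin\lambda^\ZZ$, by (H2) we may assume that $\tau(I)\subset O$, with $O$ as above, and that the sets $\tau(cI)$ avoid the orbit of $O$. Choose distinct $v_1,\dots,v_N\in I$. The vector $(b\,\Theta(cv_i))_{i\le N}$ is not affected by perturbations in $O$. It is H\"older in $(b,c)$, so for large $N$ its values form a set of Hausdorff dimension less than $N$.

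On the other hand, small perturbations near the points $\tau(v_i)$ let the values $\Theta(v_i)$ vary independently along arcs. In type I we move $\tau(v_i)$ and use that $\xi$ is a submersion. In type II we fix $\tau(v_i)$ and choose $Dh$ there so as to replace $V(v_i)$ by any nearby subspace; a quotient of two different Pl\"ucker coordinates is not constant on any open subset of the real Grassmannian. A product of $N$ arcs has dimension at least $N$, so one of these perturbations violates the identity for all $(b,c)$.

\smallskip\noindent\emph{Proof of \textup{(P6)}.}
Fix $v$ in a countable dense set. Choose distinct points $w_1,\dots,w_N\ne x$ in a given small neighborhood of $x$ in $P(x)$. Let $h$ be supported near these points, fix them, and satisfy $\log|\det Dh(w_i)|=a_i$. The orbits of $x$, $w_i$ and $\Pi w_i$ do not change, and $\Delta(w_i)$ increases by $a_i$. This gives (a).

For (b), let $c$ range over a small compact set, so that the discs $P(\tau(cv))$ avoid the orbit of the support of $h$. There is at most one point $w_i'(c)\in P(\tau(cv))$ with $\Pi w_i'(c)=\Pi w_i$. By (H3), applied to both foliations, it is a H\"older function of $c$ where it is defined. By (H4) so is $\Delta(w'_i(c))$, and this value is not affected by $h$. For large $N$ there are therefore arbitrarily small $a\in\RR^N$ such that $(\Delta(w_i)+a_i)_i$ differs from $(\Delta(w'_i(c)))_i$ for every $c$.

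\smallskip\noindent\emph{Proof of \textup{(P7)}.}
We label points of $W^s(p)\cap O$ by their images under a fixed large power of $F$, so that the labels do not depend on $h$. We must exclude the identity $q(T_vy)=q(T_vy')$, $|v|\le\rho$, for $(y,y')$ near a given pair $(y_0,y_0')$ of distinct points.

Choose small $v_1,\dots,v_N$ such that the $2N$ points $T_{v_i}y_0$ and $T_{v_i}y_0'$ are distinct. Let $Q$ and $Q'$ be small compact neighborhoods of $y_0$ and $y_0'$. For small $a\in\RR^N$, let $h^{-1}$ be, in a chart near $T_{v_i}Q$, the translation by $a_iX_i$, where the vector $X_i$ is transverse to the fibers of $q$. Let $h$ be the identity near the sets $T_{v_i}Q'$. If the identity holds for $f\circ h$ at $(y,y')\in Q\times Q'$, then
\[
q(T_{v_i}y+a_iX_i)=q(T_{v_i}y')\qquad(1\le i\le N).
\]
The maps $q$ and $T_{v_i}$ are H\"older, and $q$ has a H\"older inverse along the direction $X_i$. So these equations determine $a$ as a H\"older function on a subset of $Q\times Q'$, with an exponent independent of $N$. For large $N$ its image has measure zero. Any small $a$ outside the image gives the required perturbation.
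\end{proof}

Let $\cR\subset\cH^\infty(M)$ be the residual set of those $f\in\cR_1$ which satisfy (P4)--(P7).

\subsection{Proof of Theorem~\ref{thm:A}}
Fix $f\in\cR$, an attractor $A\ne M$, a periodic point $p\in A$, and a sequence $f_\nu\to f$ in the $C^2$ topology. We take $\nu$ so large that Proposition~\ref{pr:attr} applies to all attractors and repellers. In particular, $\cZ^1(f_\nu)$ preserves each of them and its basin. By (P4) we can fix a repeller $R$ which corresponds to some regular parameter.

\begin{lemma}\label{le:mult}
For large $\nu$, every $g\in\cZ^1(f_\nu)$ fixing $p_\nu$ satisfies $c(g)\in\lambda_\nu^\ZZ$.
\end{lemma}

\begin{proof}
We begin with a remark. Suppose that $g_\nu\in\cZ^1(f_\nu)$ fix $p_\nu$ and that $c(g_\nu)\to c\in\KK^*$. By (P4) there is a ball $I$, as close to $0$ as we wish, such that $\tau(I)\subset B(R)$ and both $I$ and $cI$ consist of regular parameters. Since $g_\nu$ preserves $B(R_\nu)$, we also have $\tau(cI)\subset B(R)$.

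Assume that the lemma fails for $g_\nu$, along a subsequence.

\smallskip\noindent\emph{Types I and II.}
Composing with a power of $F$, we may assume that $c(g_\nu)\ne1$ has modulus between $|\lambda_\nu|^{1/2}$ and $|\lambda_\nu|^{-1/2}$. If $c(g_\nu)\to1$, replace $g_\nu$ by a power whose multiplier is at a small but definite distance from $1$. So we may assume that $c(g_\nu)\to c\notin\lambda^\ZZ$. Passing to the limit in \eqref{eq:Theta}, we find that $\Theta(cv)/\Theta(v)$ is constant on a ball in $I$. This contradicts (P5).

\smallskip\noindent\emph{Type III.}
By Proposition~\ref{pr:attr} we may assume that $g_\nu$ is the identity on $A_\nu$ and that $c(g_\nu)\ne1$. We replace $g_\nu$ by an element that equals $F^{-j_\nu}$ on $A_\nu$ and has $c(g_\nu)\to c$, in one of two ways.
\begin{enumerate}
\item[(i)] If $|c(g_\nu)|=1$ infinitely often, we take powers of $g_\nu$ so that $|c|=1$ and $c\ne1$. Here $j_\nu=0$.
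\item[(ii)] Otherwise we may assume that $|c(g_\nu)|<1$. The group $\KK^*/\lambda_\nu^\ZZ$ is compact, so $c(g_\nu)^m\lambda_\nu^{-j}$ is arbitrarily close to $1$ for some arbitrarily large $m$ and $j$. Using $g_\nu^mF^{-j}$ we get $c=1$ and $j_\nu\to\infty$.
\end{enumerate}
Choose $v\in I$ as in (P6). Put $x=\tau(v)$, $x'=\tau(cv)$, $x_\nu=\tau_\nu(v)$ and $x_\nu'=g_\nu x_\nu$. Then $x'_\nu\to x'$. The set $\Pi(\partial P(x'_\nu))$ stays at a definite distance from $p_\nu$.

Let $w\in P(x)$ be close to $x$, and let $w_\nu\in P(x_\nu)$ converge to $w$. Join $x_\nu$ to $w_\nu$ by a short path $\gamma_t$ in $P(x_\nu)$. Then $g_\nu\gamma_t$ is a path in the unstable manifold of $x'_\nu$. While it stays in $P(x'_\nu)$, Lemma~\ref{le:cont} applied to $g_\nu\gamma_t$ and $g_\nu\Pi\gamma_t$ gives
\[
\Pi(g_\nu\gamma_t)=g_\nu\Pi\gamma_t=F^{-j_\nu}\Pi\gamma_t .
\]
The right side is close to $p_\nu$, so the path never reaches $\partial P(x'_\nu)$. Hence $w'_\nu=g_\nu w_\nu$ belongs to $P(x'_\nu)$ and satisfies $\Pi w'_\nu=F^{-j_\nu}\Pi w_\nu$. By \eqref{eq:inv}, $\Delta(w'_\nu)=\Delta(w_\nu)$.

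Let $w'\in P(x')$ be a limit point of $w'_\nu$. In case (i) we get $\Pi w'=\Pi w$ and $\Delta(w')=\Delta(w)$. In case (ii) we get $\Pi w'=p$, so $w'=x'=x$ and $\Delta(w)=\Delta(x)=0$. As $w$ was any point of $P(x)$ near $x$, either conclusion contradicts (P6).
\end{proof}

\begin{lemma}\label{le:basin}
For large $\nu$, every $g\in\cZ^1(f_\nu)$ with $gp_\nu=p_\nu$ and $c(g)=1$ is the identity on $B(A_\nu)$.
\end{lemma}

\begin{proof}
These elements form a group $G_\nu$. They commute with all the maps $T_v$ and fix every point $\tau_\nu(v)$. Choose a regular $v_0$ with $x=\tau(v_0)\in B(R)$, and a small box $O$ around $x$. Choose a ball $Y\subset W^s_\loc(p)$ centered at $p$, and $\rho>0$, such that $T_{v_0+v}Y\subset O$ for $|v|\le\rho$. Define
\[
\Phi_\nu(y)=\big(q(T_{v_0+v}\,y)\big)_{|v|\le\rho},\qquad y\in Y,
\]
with values in the space of continuous functions of $v$. The limit map $\Phi$ is injective by (P7). We check the invariance required in Lemma~\ref{le:trap}. Let $g\in G_\nu$.

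If $u=d$, then $g$ fixes $x_\nu=\tau_\nu(v_0)$ and multiplies $\xi$ by a constant on the component of $B(R_\nu)$ containing $x_\nu$. Since $\xi(x_\nu)\ne0$, the constant is $1$. Hence $\Phi_\nu(gy)=\Phi_\nu(y)$ whenever $y,gy\in Y$.

If $u<d$, Proposition~\ref{pr:attr} gives $g=f_\nu^k$ on $R_\nu$ for some $k$. Suppose that $k\ne0$. If $x''\in B(R_\nu)$ is fixed by $g$, then its $\alpha$-limit set is fixed pointwise by $g$, and hence by $f_\nu^k$. So $x''$ lies on the unstable manifold of one of the finitely many fixed points of $f_\nu^k$. These manifolds meet $O$ in countably many plaques. The continuous map $v\mapsto q(\tau_\nu(v_0+v))$, $|v|\le\rho$, therefore takes countably many values, and so it is constant. This is impossible for large $\nu$. Indeed, the limit map is not constant, by (P7) applied to $x$ and a nearby point $T_{v_1}x$.

Thus $g$ is the identity on $R_\nu$. It follows that $\dist(f_\nu^{-n}gy,f_\nu^{-n}y)\to0$ as $n\to+\infty$, uniformly for $y$ in compact subsets of $B(R_\nu)$. Let $\gamma$ join $p_\nu$ to $y$, with $\gamma\cup g(\gamma)\subset Y$. The path $T_{v_0+v}\gamma$ starts at a fixed point of $g$. Both this path and its image $T_{v_0+v}\,g(\gamma)$ under $g$ lie in $O$. Lemma~\ref{le:cont} for $f_\nu^{-1}$ gives $q(T_{v_0+v}\,gy)=q(T_{v_0+v}\,y)$, as required.

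By Lemma~\ref{le:trap}, for large $\nu$ the group $G_\nu$ acts trivially on $W^s(p_\nu)$. By (H2) it acts trivially on $B(A_\nu)$.
\end{proof}

We can now finish the proof. The sequence $f_\nu$ was arbitrary. So Proposition~\ref{pr:attr} and Lemmas~\ref{le:mult} and~\ref{le:basin} show that each $f\in\cR$ has a $C^2$-open neighborhood $\mathcal T_f\subset\cH^2(M)$ with the following property. If $f'\in\mathcal T_f$, $g\in\cZ^1(f')$ and $A$ is an attractor of $f'$, then $g=(f')^{k(A)}$ on $B(A)$ for some integer $k(A)$. When $A=M$ this is just Proposition~\ref{pr:attr}.

Suppose that $x$ lies in the closures of two basins $B(A)$ and $B(A')$. By continuity, $(f')^{k(A)}$ and $(f')^{k(A')}$ have the same value and the same derivative at $x$. All periodic points of $f'$ are hyperbolic, so $k(A)=k(A')$. The finitely many closures of basins cover the connected manifold $M$. Hence all the $k(A)$ are equal, and $g$ is a power of $f'$.

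The set $\mathcal T=\bigcup_{f\in\cR}\mathcal T_f$ is $C^2$-open and contains $\cR$. The latter is $C^\infty$-dense in $\cH^\infty(M)$, and therefore $C^r$-dense in $\cH^r(M)$ for every $r$. This proves Theorem~\ref{thm:A}. \qed

\section{Further questions}

Theorem~\ref{thm:A} settles all three forms of Smale's problem inside $\cH^r(M)$ for $r\ge2$. It does not settle the problem in the whole of $\Diff^r(M)$. Our arguments start from periodic points whose stable manifolds fill the manifold densely, and we know no substitute for these without hyperbolicity or a $C^r$ closing lemma. Two narrower questions also remain.

\medskip
\noindent\emph{1. Is the centralizer trivial on a $C^1$-open and dense set of Anosov diffeomorphisms?}

\smallskip
This is the only part of the first question of \cite{RV} that is decided neither by Theorem~\ref{thm:A} nor by \cite{BCVW}. The series $\Delta$ and $S$ need not converge for $C^1$ diffeomorphisms.

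\medskip
\noindent\emph{2. Does Theorem~\ref{thm:B} hold for basic sets of saddle type, or within the volume preserving diffeomorphisms?}

\smallskip
In both settings \cite{RV} provides a residual set. Our proof uses that an attractor contains its unstable manifolds, and that the Jacobian can be perturbed.

\end{document}
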